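\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[framemethod=tikz]{mdframed}
\usepackage[shortlabels]{enumitem}
\setlist{itemsep=1pt,topsep=3pt}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\val}{val}

\title{A Constant-Factor Approximation Algorithm for\\ Min-Sum $k$-Clustering with Outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
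\maketitle

\begin{abstract}
In min-sum $k$-clustering with outliers, one discards $m$ of $n$ given points and divides the rest into $k$ clusters so as to minimize the sum of all distances inside the clusters. We give a deterministic polynomial-time constant-factor approximation algorithm that exceeds neither $k$ nor $m$. Both numbers are part of the input. The result holds in every metric space and for every fixed integer power of the distance, which includes squared Euclidean distance in any dimension. The previous constant-factor guarantee, due to Banerjee, Ostrovsky, and Rabani, requires discarding $\eps(n-m)$ additional points.

We start from an idea in the parallel $k$-means algorithm of Cohen-Addad, Kuhn, and Parsaeian: one can resolve the conflicts of a primal-dual algorithm within each scale of dual values and still keep the Lagrangian Multiplier Preserving (LMP) property. This brings us close to the required number of clustered points. To close the remaining gap, we show that the instances on which it persists decompose into independent facility location problems.
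\end{abstract}

\section{Introduction}\label{sec:intro}

The min-sum objective charges a clustering for every pair of points that it puts into the same cluster. It was introduced by Sahni and Gonzalez~\cite{SG76} and has been studied mainly for metric and for squared Euclidean distances. Unlike in $k$-median or $k$-means, the cost of a point grows with the size of its cluster. A single noisy point is thus paid for many times, and it is natural to let an algorithm discard a prescribed number $m$ of outliers.

For center-based objectives, outliers proved to be a substantial obstacle. Charikar, Khuller, Mount, and Narasimhan~\cite{CKMN01} gave a constant approximation for $k$-median that discards $(1+\eps)m$ points. Seven years later, Chen~\cite{Chen08} removed the violation, and for $k$-means this was done another ten years later by Krishnaswamy, Li, and Sandeep~\cite{KLS18}. We study the corresponding question for the min-sum objective.

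\begin{mdframed}[hidealllines=true,backgroundcolor=gray!15]
\begin{center}
\textbf{\boldmath Can min-sum $k$-clustering with $m$ outliers be approximated within a constant factor, without extra clusters and without extra outliers?}
\end{center}
\end{mdframed}

For constant $k$ the answer is positive, since the approximation scheme of~\cite{FKKR03} extends to outliers~\cite{BOR21}. Much less is known when $k$ is part of the input. Without outliers, Bartal, Charikar, and Raz~\cite{BCR01} obtained a polylogarithmic ratio, as well as a constant ratio with $O(k)$ clusters. Behsaz, Friggstad, Salavatipour, and Sivakumar~\cite{BFSS19} improved the former to $O(\log n)$ in general metrics.

The closest work to ours is that of Banerjee, Ostrovsky, and Rabani~\cite{BOR21}. For metric and for squared Euclidean distances, they find $k$ clusters of cost $O(\eps^{-3})\cdot\OPT$ that contain at least $(1-\eps)(n-m)$ points. For a constant ratio, their algorithm may therefore discard a constant fraction of the whole input, however small $m$ is. We show that no additional point has to be discarded.

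\begin{mdframed}[hidealllines=true,backgroundcolor=gray!15]
\textbf{\boldmath Main Theorem. For every fixed integer $p\geq1$, there is a deterministic polynomial-time $O(1)$-approximation algorithm for min-sum $k$-clustering with $m$ outliers, where a pair of points costs the $p$-th power of its distance in an arbitrary metric. The solution has at most $k$ clusters and at most $m$ outliers.}
\end{mdframed}

The constant depends only on $p$. It is large, and we do not try to optimize it. An approximation scheme is impossible unless $\mathrm{P}=\mathrm{NP}$. Already for $m=0$, it is NP-hard to beat the ratio $1.415$ in general metrics~\cite{CKL21} and $1.056$ for squared Euclidean distances~\cite{KLRSZ25}. The theorem allows $m=0$, but our subject is the exact outlier constraint, which accounts for most of the proof.

Our starting point is the Lagrangian Multiplier Preserving (LMP) facility location algorithm of Cohen-Addad, Kuhn, and Parsaeian~\cite{CKP25}, a parallel version of the algorithm of Jain and Vazirani~\cite{JV01}. They arrange that only facilities of the same scale are in conflict, choose a ruling set of the conflict graph, and treat the group around each chosen facility as one unit. This works because only the opening costs have to be paid exactly. Their purpose is to save rounds of communication. We use such groups to control the sizes of clusters.

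\subsection{Further Related Work}

\paragraph{Min-Sum Clustering.}
Guttmann-Beck and Hassin~\cite{GH98} related the objective to balanced $k$-median and obtained a $2$-approximation for fixed $k$. Hassin and Or~\cite{HO10} treated penalties for fixed $k$. Recent work gives approximation schemes parameterized by $k$~\cite{KLRSZ25,KLRSZ26}, quasi-polynomial schemes for restricted metrics~\cite{NRS23}, and dimension reduction and coresets~\cite{DK26}. Primal-dual algorithms appear in~\cite{BCR01,BOR21}. From this line of work we take the dual with one constraint per cluster, and the observation that an overfull cluster can pay for being split.

\paragraph{Removing Small Violations.}
Li and Svensson~\cite{LS16} showed how to get rid of a constant number of extra centers in $k$-median. Cohen-Addad, Grandoni, Lee, Schwiegelshohn, and Svensson~\cite{CGLSS25} combine a pseudo-approximation with a separate algorithm for stable instances. We make the same case distinction, with a different notion of stability and a different algorithm for the stable case.

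\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation and treats a weighted facility location problem. Section~\ref{sec:overview} explains the main ideas informally. Section~\ref{sec:high} gives an algorithm that misses the required coverage by a small amount and shows how to restore the number of clusters. Section~\ref{sec:exact} removes the loss in coverage, and Section~\ref{sec:main} proves the main theorem.

\section{Problem Definition and Preliminaries}\label{sec:prelim}

\subsection{Mathematical Definitions and Notation}
The input is a set $P$ of $n$ points with integer costs $c(x,y)=d(x,y)^p$, where $d$ is a metric in which distinct points may have distance $0$. Constants hidden in $O(\cdot)$ may depend on $p$. We write $[a]^+=\max\{a,0\}$ and $\alpha(X)=\sum_{x\in X}\alpha_x$. For $X\subseteq P$, let
\[
c(z,X)=\sum_{x\in X}c(z,x)\qquad\text{and}\qquad \cost(X)=\frac12\sum_{x\in X}c(x,X).
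\]
The \emph{center} $z_X$ is a point of $X$ that minimizes $c(\cdot,X)$. We have $c(x,y)\leq 2^{p-1}(c(x,z)+c(z,y))$. Summing and averaging gives the following bounds for all $x,y,z\in P$ and $X,Y\subseteq P$:
\begin{gather}
\cost(X)=O\big(|X|\,c(z,X)\big),\qquad |X|\,c(z_X,X)\leq2\cost(X),\label{eq:center}\\
\cost(X\cup Y)\leq\cost(X)+\cost(Y)+O\big(|X|\,c(z,Y)+|Y|\,c(z,X)\big),\label{eq:union}\\
|X|\,c(x,y)=O\big(c(x,X)+c(y,X)\big).\label{eq:average}
\end{gather}

\subsection{The Min-Sum Problem with Outliers}
A \emph{clustering} $\C$ is a family of disjoint subsets of $P$, which need not cover $P$. Its cost is the sum of the costs of its clusters, and $\cov(\C)$ is the number of points that it covers. The problem is to minimize $\cost(\C)$ subject to $|\C|\leq k$ and $\cov(\C)\geq n-m$, where $1\leq k\leq n$. We denote the optimum by $\OPT$.

For most of the paper, we replace the bound $k$ by a rational \emph{price} $\sigma\geq1$ per cluster, measured in points. The \emph{value} of a clustering is
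\[
\val(\C)=\cov(\C)-\sigma|\C|.
\]
When two clusterings $\A$ and $\B$ are compared, their clusters are regarded as distinct objects. A point is \emph{shared} if both clusterings cover it and \emph{private} if exactly one does. Its \emph{load} $g(x)$ is the sum of $c(x,C)$ over the clusters $C$ of $\A$ and $\B$ that contain $x$. Thus $g(P)=2(\cost(\A)+\cost(\B))$.

\subsection{The Weighted Facility Location Problem}
Here we are given clients in $P$ and facilities $i$, each with a location $z_i\in P$, a weight $w_i>0$, and an opening cost $f_i\geq0$. Serving a client $x$ at an open facility $i$ has connection cost $w_ic(x,z_i)$. The next lemma adapts~\cite{JV01,CKMN01} to weights.

\begin{lemma}\label{lem:fl}
The following can be computed in polynomial time.
\begin{enumerate}[(a)]
\item Given a penalty $E\geq0$ per unserved client, a solution for which opening cost plus penalties plus $3^{-p}$ times the connection cost is at most the minimum total cost of any solution.
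\item Given $t$, an $O(1)$-approximately cheapest solution that serves $t$ clients, if there is such a solution.
\end{enumerate}
\end{lemma}
\begin{proof}
Raise the values $\beta_x$ of all unfrozen clients from $0$ at unit rate, and handle the following events one at a time. When $\sum_x[\beta_x-w_ic(x,z_i)]^+=f_i$, declare $i$ paid and freeze all unfrozen $x$ with $\beta_x\geq w_ic(x,z_i)$. When $\beta_x$ reaches $w_ic(x,z_i)$ for a paid $i$, freeze $x$. In both cases, $i$ is the witness of $x$. At all times, every solution that serves a set $X$ has opening plus connection cost at least $\beta(X)$.

Say that $x$ contributes to $i$ if $\beta_x>w_ic(x,z_i)$. Scan the paid facilities by nondecreasing weight, and open each one that has no contributor in common with an open facility. Let $x$ be frozen with a witness $i$ that is not opened. Then some $y$ contributes to $i$ and to an open $i'$ with $w_{i'}\leq w_i$. The client $y$ was frozen by the time $i$ was paid, so $\beta_y\leq\beta_x$. Hence $d(x,z_{i'})\leq3(\beta_x/w_{i'})^{1/p}$, and $x$ can be served at cost $3^p\beta_x$. The contributors of an open facility pay exactly for its opening and for their own connections. For (a), stop at time $E$ and serve the frozen clients.

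For (b), guess the largest opening cost $f_{\max}$ in an optimal solution and delete all more expensive facilities. Stop after the first event that leaves at least $t$ clients frozen, and serve the first $t$ of them. Only a facility paid in the last event can have unserved contributors. The cost is therefore at most $f_{\max}$ plus $3^p$ times the sum of the $t$ smallest $\beta_x$. This sum is at most the optimum.
\end{proof}

\section{Technical Overview}\label{sec:overview}

Guess a budget $B$ with $\OPT\leq B\leq2\OPT$. For every price $\sigma$, an optimal solution has value at least $V=n-m-\sigma k$. Our main task is to reach value $V$ at cost $O(B)$.

\paragraph{Challenge 1: An LMP Algorithm with Size-Dependent Costs.}
Suppose that dual ascent pays for a small and a large cluster that overlap. The points of the small one cannot afford to join the large one, while the points of the large one would inflate the small one. This is where~\cite{BOR21} discards points. Following~\cite{CKP25}, we first resolve conflicts within each scale of dual values, which divides the points into groups. All remaining conflicts are directed from smaller to larger scales, so distances along a chain of conflicts form a geometric series. We then open the smallest paid cluster and let it absorb whole groups, largest scale first. We stop as soon as the absorbed points can pay in place of the points that are left out.

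\paragraph{Challenge 2: Interpolating Between Two Solutions.}
The LMP algorithm gives a cheap solution of value below $V$ and a possibly very expensive one of value above $V$. We reroute points so that the intersection graph of the two solutions becomes a forest. Cutting this forest yields compatible exchanges that each gain $O(\sigma)$, and we perform the most efficient ones. Altogether, this reaches value $V-\sigma/20$ at cost $O(B)$.

\paragraph{Challenge 3: The Last Few Points.}
Lagrangian bounds alone cannot close the gap. Take $s$ coincident points and, far away, $2s$ points at mutual distance $1$. One cluster of $s+1$ points costs $\Omega(s^2)$, while a convex combination of the two sets covers $s+1$ points at cost $O(s)$. In addition, an indivisible exchange may involve many clusters. To take in one distant point, a cluster may have to pass most of its points to larger clusters, which may have to shrink in turn.

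If some clustering of cost $KB$ has value $V+\sigma/20$, for a large constant $K$, we simply aim for that value. Otherwise the instance is \emph{stable}. In particular, no cluster of our current solution can be saved cheaply. We show that the chains of shrinking clusters can then be arranged in disjoint trees, whose costs can be approximated recursively. What remains is weighted facility location with some optional \emph{sites} of price $\sigma$.

\paragraph{Challenge 4: Choosing the Sites.}
By stability, every closed site has $\Omega(\sigma)$ unserved points next to it. Let $D$ be the smallest distance between an open and a closed site. The unserved points at that closed site can replace all points that are served over a distance of more than $D/8$. After this replacement, sites at distance at least $D$ do not interact, while sites at distance less than $D$ are both open or both closed. A knapsack computation now finds a good solution.

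\paragraph{Challenge 5: From Prices to {\it k} Clusters.}
A search over $\sigma$ gives two solutions of cost $O(B)$ that satisfy both constraints on average. A greedy pairing of their clusters makes all clusters disjoint without lowering the average coverage. We keep the $k$ largest.

\section{High-Level Min-Sum Algorithm}\label{sec:high}

\subsection{LMP Algorithm Description}
Fix a reward $\gamma>0$ per covered point and let $\lambda=\sigma\gamma$. We maintain dual values $0\leq\alpha_x\leq\gamma$ with
\begin{equation}\label{eq:dual}
\alpha(F)\leq\lambda+|F|\,c(z,F)\qquad\text{for all }F\subseteq P\text{ and }z\in P.
\end{equation}
The pair $(F,z)$ is \emph{tight} if equality holds. The procedure is given as Algorithm~\ref{alg:lmp}.

\begin{algorithm}[ht]
\caption{LMP Algorithm}\label{alg:lmp}
\textbf{Step I: Dual Ascent.} Raise the values $\alpha_x$ of all unfrozen points from $0$ at unit rate until time $\gamma$. When a pair $(F,z)$ with an unfrozen point in $F$ is tight, freeze all unfrozen $x\in F$ and give them the \emph{witness} $(F_x,z_x)=(F,z)$. Points that are never frozen stay uncovered.

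\smallskip
\textbf{Step II: Groups.} A frozen point $x$ has \emph{level} $i$ if $2^i\leq\alpha_x^{1/p}<2^{i+1}$. For each level $i$ separately, scan the witnesses of its points by nondecreasing size, and select each one that is disjoint from those selected before. Assign a point $x$ of level $i$ to the selected witness that contains it. If there is none, assign it to a selected witness that meets $F_x$ and is no larger than $F_x$. The points assigned to one witness form a \emph{group} $G$ of level $i$, and we call that witness $(F_G,z_G)$.

\smallskip
\textbf{Step III: Clusters.} While groups remain, do the following.
\begin{enumerate}[(a)]
\item Let $(F,z)$ be a smallest witness of a remaining group. Let $\U$ consist of the groups that meet $F$. As long as the witness of a remaining group $H\notin\U$ meets a group in $\U$, add $H$ to $\U$.
\item Sort $\U$ by nonincreasing level. Let $T$ be the union of the shortest prefix for which $\alpha(T\setminus F)\geq2\alpha(F\setminus T)$, and let $H$ be its last group. Remove the groups of this prefix.
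\item Cut sets $Y$ with $4\lambda\leq\alpha(Y)<5\lambda$ from $H\setminus F$ until the rest $Y_0$ has $\alpha(Y_0)<4\lambda$. Output each set $Y$ as a cluster, and output the rest of $T$ as one more cluster.
\end{enumerate}
\end{algorithm}

Step I runs in polynomial time. Fix $z$, the size $s$ of $F$, and the number $j\geq1$ of its unfrozen points. The first such set to become tight consists of the $j$ unfrozen points closest to $z$ and the $s-j$ frozen points with the largest $\alpha_x-s\,c(x,z)$. There are at most $n$ events, and each multiplies the common denominator by at most $n$. Step III(c) is possible because $\alpha_x\leq\gamma\leq\lambda$.

\subsection{Analysis of the LMP Algorithm}
Write $r_x=\alpha_x^{1/p}$. If $(F,z)$ is tight and $w\in F$, then \eqref{eq:dual} for $F\setminus\{w\}$ gives $\alpha_w\geq c(z,F)+(|F|-1)c(w,z)$. Therefore
\begin{equation}\label{eq:tight}
c(z,F)\leq\alpha_w\qquad\text{and}\qquad d(w,z)\leq r_w/|F|^{1/p}.
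\end{equation}

\begin{lemma}\label{lem:groups}
Let $G$ be a group of level $i$. Then $|F_G|>\lambda/2^{p(i+1)}$, and $d(x,z_G)\leq3r_x/|F_G|^{1/p}$ for all $x\in G$. Every other group that meets $F_G$ has level less than $i$.
\end{lemma}
\begin{proof}
Every point has the largest dual value in its own witness. So all points of $F_G$ have level at most $i$, and those of level $i$ belong to $G$. Together with $\alpha(F_G)\geq\lambda$, this gives the first and the last claim. For $x\in F_G$, the distance bound follows from \eqref{eq:tight}. Otherwise there is a point $w\in F_x\cap F_G$, and we have $r_w\leq r_x$ and $|F_x|\geq|F_G|$. Apply \eqref{eq:tight} along the path $x,z_x,w,z_G$.
\end{proof}

Step III maintains that the witness of every remaining group consists of remaining points. Indeed, if $F_H$ meets a group $G\neq H$ of the removed prefix, then $H$ lies in $\U$ and has a higher level than $G$, so it is removed as well. In particular, $\U$ covers $F$, and the prefix in (b) exists. It is nonempty because $\alpha(F)>0$.

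\begin{lemma}\label{lem:iteration}
The $\ell$ clusters of one iteration of Step III have total cost $O(\alpha(T)-\lambda\ell)$.
\end{lemma}
\begin{proof}
Let $s=|F|$. We first show by induction that every $G\in\U$ of level $i$ satisfies $s^{1/p}d(z_G,z)\leq4\cdot2^{i+1}$. All remaining witnesses have size at least $s$. If $G$ contains a point $w\in F$, then Lemma~\ref{lem:groups} and \eqref{eq:tight} give the bound $4r_w$. Otherwise $G$ was added because of a point $w\in F_G\cap G'$, where $G'\in\U$ has level $j<i$. This gives the bound $r_w+3r_w+4\cdot2^{j+1}\leq4\cdot2^{i+1}$. By Lemma~\ref{lem:groups}, it follows that
\begin{equation}\label{eq:reach}
s\,c(x,z)\leq11^p\alpha_x\qquad\text{for all }x\in T.
\end{equation}

Let $i$ be the level of $H$ and $\theta=2^{pi}$. Put $T'=T\setminus H$, $X=T'\setminus F$, and $Z=(F\cap T)\cup X$. The last cluster is $Z\cup Y_0$. Since the prefix is shortest, $\alpha(X)<2\alpha(F\setminus T')$. So $F\setminus T'$ is nonempty, and its points have level at most $i$. Hence $\alpha(X)=O(s\theta)$, and $c(z,F)=O(\theta)$ by \eqref{eq:tight}. All points of $T$ have dual value at least $\theta$, so $|Z|=O(s)$. With \eqref{eq:reach}, we get
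\[
c(z,Z)=O(\theta)\qquad\text{and}\qquad\cost(Z)=O\big(s\,c(z,F)+\alpha(X)\big).
\]
A set $Y\subseteq H$ with $\alpha(Y)<5\lambda$ has $O(\lambda/\theta)=O(|F_H|)$ points. So $\cost(Y)=O(\alpha(Y))$ by Lemma~\ref{lem:groups} and \eqref{eq:center}. Moreover, $|Y_0|\,c(z,Z)+|Z|\,c(z,Y_0)=O(\alpha(Y_0))$. By \eqref{eq:union}, the total cost is $O(s\,c(z,F)+\alpha(T\setminus F))$. Finally, since $(F,z)$ is tight,
\[
\alpha(T)-\lambda\ell=s\,c(z,F)+\alpha(T\setminus F)-\alpha(F\setminus T)-\lambda(\ell-1)\geq s\,c(z,F)+\tfrac14\alpha(T\setminus F).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:lmp}
There is a constant $\Lambda$ such that the output $\C_\gamma$ of Algorithm~\ref{alg:lmp} and every clustering $\OO$ satisfy
\[
\cost(\C_\gamma)\leq\Lambda\cdot\big(2\cost(\OO)+\gamma\cdot(\val(\C_\gamma)-\val(\OO))\big).
\]
\end{theorem}
\begin{proof}
Let $S=\sum_{x\in P}(\gamma-\alpha_x)$. Uncovered points have $\alpha_x=\gamma$, so Lemma~\ref{lem:iteration} gives $\gamma\val(\C_\gamma)\geq S+\cost(\C_\gamma)/\Lambda$. Applying \eqref{eq:dual} and \eqref{eq:center} to the clusters of $\OO$ gives $\gamma\val(\OO)\leq S+2\cost(\OO)$.
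\end{proof}

\subsection{Approaching the Target Value}
Let $\A$ and $\B$ be two clusterings, and order all their clusters by size, breaking ties arbitrarily. Let $U_C$ be the set of shared points whose larger cluster is $C$. For each nonempty $U_C$, we choose a \emph{representative} $u_C\in U_C$ and call the other cluster of $u_C$ the \emph{parent} of $C$. Parents are smaller, so this defines a forest in which every edge joins $\A$ to $\B$. Let $N^+$ be the union of $N$ and the sets $U_C$ of its children $C$.

\begin{lemma}\label{lem:forest}
In polynomial time, one can choose the representatives so that $\sum_N\cost(N^+)=O(\cost(\A)+\cost(\B))$.
\end{lemma}
\begin{proof}
Choose them independently and uniformly at random. The set $N^+$ is covered by the following \emph{parts}: the sets $U_C$ of the children of $N$, and the singletons of $N$, which represent themselves. Each part $U$ has a representative $u\in N$. By the triangle inequality,
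\[
\cost(N^+)\leq\sum_U\cost(U)+O\Big(\sum_{U\neq U'}|U'|\,c(u,U)+\sum_{U\neq U'}|U||U'|\,c(u,u')\Big).
\]
Over all $N$, the first sums add up to at most $\cost(\A)+\cost(\B)$. The expected total size of the parts represented by a fixed point of $N$ is at most $2$. By independence, the third sum thus has expectation $O(\cost(N))$. In the second sum, only the parts $U=U_C$ contribute. Given $u_C$, the other parts have expected total size at most $2|N|\leq2|C|$. By \eqref{eq:average},
\[
\mathbb{E}\big[|C|\,c(u_C,U_C)\big]=O\Big(\sum_{x\in U_C}c(x,C)\Big)=O(\cost(C)).
\]
This proves the bound in expectation. Whether a given pair of points lies in $N^+$ depends on at most two representatives, so the method of conditional expectations applies.
\end{proof}

\begin{lemma}\label{lem:exchange}
Suppose that $M=\val(\B)-\val(\A)>0$. In polynomial time, one can compute a list of \emph{exchanges}, each with a gain in $(0,12\sigma]$ and a nonnegative fee, with the following properties.
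\begin{enumerate}[(a)]
\item The gains sum to at least $M/2$, and the fees sum to $O(\cost(\A)+\cost(\B))$.
\item Any subset of the exchanges can be applied to $\A$. This raises the value by at least the sum of their gains and the cost by at most the sum of their fees.
\end{enumerate}
\end{lemma}
\begin{proof}
Give each point the fee $h(x)=\sum_{N:\,x\in N^+}c(x,N^+)$. By Lemma~\ref{lem:forest}, $h(P)=O(\cost(\A)+\cost(\B))$. While a cluster of $\B$ has at least $2\sigma$ private points, set aside $\lceil2\sigma\rceil$ of them and stop counting them as private. Making them a new cluster is an exchange. Its gain is at least half their number, and its fee is the sum of their fees.

Let $n_C$ be the number of private points left in $C$. Define $w(C)=\sigma-n_C$ for $C\in\A$ and $w(C)=n_C-\sigma$ for $C\in\B$. Then $w(C)\leq\sigma$, and $M$ equals $\sum_Cw(C)$ plus the number of points set aside.

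A set $Z$ of nodes of the forest is applied as follows. Close the clusters of $Z\cap\A$ and drop their private points. Open the clusters of $Z\cap\B$ with their private points. Open every other neighbor of $Z\cap\A$ as an initially empty cluster. Now every edge has an open endpoint. A shared point of a closed cluster lies in some $U_C$, and we put it into $C$ or the parent of $C$, whichever is open. The value rises by at least $w(Z)$ minus $\sigma$ for each neighbor outside $Z$. Every resulting cluster lies in some $N^+$, so the cost rises by at most the fees of the moved and the newly covered points. Accordingly, the fee of $Z$ is that of all points in $Z\cap\A$ and all private points in $Z\cap\B$.

We now define a set $Z(C)$ and a number $q(C)<5\sigma$ for every node, from the leaves up. Suppose that the positive $q$-values of the children of $C$ sum to less than $4\sigma$. Then $Z(C)$ consists of $C$ and the sets of all its children, and $q(C)$ is $w(C)$ plus the $q$-values of all its children. Otherwise $C$ is a \emph{separator}, with $Z(C)=\emptyset$ and $q(C)=-\sigma$. In that case, divide the children with positive $q$-value greedily into bundles whose $q$-sums lie in $[4\sigma,13\sigma)$. The union of the sets of a bundle is an exchange, with gain equal to its $q$-sum minus $\sigma$. Finally, every root $C$ with $q(C)>0$ yields the exchange $Z(C)$ with gain $q(C)$.

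These node sets are disjoint. Their outside neighbors are separators, and each gain accounts for $\sigma$ per adjacent separator. This proves (b) and the bound on the fees. A separator has $w(C)\leq q(C)+2\sigma$. Hence $\sum_Cw(C)$ is at most the sum of the $q$-values of the roots and of the children of separators, plus $2\sigma$ per separator. Every separator has a bundle, and every bundle has gain at least $3\sigma$. So this quantity is at most twice the total gain of the node sets, which proves (a).
\end{proof}

\begin{theorem}\label{thm:coarse}
Given $\sigma\geq1$, $B\geq1$, and $V$, one can in polynomial time either find a clustering of value at least $V-\sigma/20$ and cost $O(B)$, or correctly report that no clustering has value at least $V$ and cost at most $B$.
\end{theorem}
\begin{proof}
Assume that such a clustering exists. If the construction below fails to meet the claimed bounds, we report the contrary. If $V\leq0$, return the empty clustering. By Theorem~\ref{thm:lmp}, for all $\gamma$,
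\begin{equation}\label{eq:lmp}
\val(\C_\gamma)\geq V-2B/\gamma\qquad\text{and}\qquad\cost(\C_\gamma)\leq\Lambda\big(2B+\gamma(\val(\C_\gamma)-V)\big).
\end{equation}
Start with $\gamma=40B/\sigma$, and return $\C_\gamma$ if its value is at most $V$. Otherwise halve $\gamma$ until $\val(\C_\gamma)\leq V$ or $\gamma\leq B/n$. If the value is still above $V$, the cost is at most $3\Lambda B$ and we are done.

Otherwise let $\A=\C_\gamma$, $\B=\C_{2\gamma}$, and $M=\val(\B)-\val(\A)$. Then $\val(\A)\leq V<\val(\B)$, and \eqref{eq:lmp} gives $\cost(\A)=O(B)$ and $\cost(\B)=O(B+\gamma M)$. If $M\leq4B/\gamma$, return $\B$. If not, the exchanges of Lemma~\ref{lem:exchange} have total gain at least $M/2\geq V-\val(\A)$ and total fee $O(\gamma M)$. Take them by increasing ratio of fee to gain until the gain reaches $V-\val(\A)$. The gain taken is at most $2B/\gamma+12\sigma$, so the fee is $O(B+\gamma\sigma)=O(B)$.
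\end{proof}

\subsection{Restoring the Number of Clusters}

\begin{theorem}\label{thm:concave}
Let $\A$ and $\B$ be clusterings, and let $a,b\geq0$ satisfy $a+b=1$ and $a|\A|+b|\B|\leq k$. In polynomial time, one can find a clustering $\C$ with $|\C|\leq k$, $\cov(\C)\geq a\cov(\A)+b\cov(\B)$, and $\cost(\C)=O(\cost(\A)+\cost(\B))$.
\end{theorem}
\begin{proof}
Give weight $y_C=a$ to the clusters of $\A$ and $y_C=b$ to those of $\B$. We replace them by disjoint weighted sets, without raising $\sum y_C$ or lowering $\sum y_C|C|$. Loads refer to the original clusterings.

Let $C$ be a largest remaining cluster and $J$ the set of its currently shared points. If $J=\emptyset$, output $C$ with its weight and remove it. Otherwise let $u\in J$ have the least load, and let $N$ be the other cluster of $u$. Put $t=|N\setminus C|\leq|C|$, and let $Y$ consist of the $[t-|C\setminus J|]^+$ points of $N\setminus C$ closest to $u$. Output $T=C\cup Y$ with weight $1=y_C+y_N$. Remove $C$ and $N$, and delete the points of $T$ from all other clusters.

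Each point of $C\setminus J$ gains weight $y_N$. The only points that lose weight are those of $N\setminus T$. There are at most $|C\setminus J|$ of them, and each loses $y_N$. If $Y\neq\emptyset$, then $|Y|/t=1-|C\setminus J|/t\leq|J|/|C|$. Hence $|Y|\leq|J|$ and $|C|\,c(u,Y)\leq|J|\,c(u,N)$. By \eqref{eq:union},
\[
\cost(T)\leq\cost(C)+\cost(N)+O(|J|\,g(u))\leq\cost(C)+\cost(N)+O(g(J)).
\]
The sets $J$ of different steps are disjoint, which bounds the total cost. The output sets have weights in $[0,1]$ that sum to at most $k$. So the $k$ largest of them contain at least $\sum y_T|T|$ points.
\end{proof}

\section{Reaching the Target Value Exactly}\label{sec:exact}

In this section, we remove the loss of $\sigma/20$ from Theorem~\ref{thm:coarse}. We are given $\sigma\geq1$, $B\geq1$, and $V$, and we assume that some clustering $\OO$ has $\cost(\OO)\leq B$ and $\val(\OO)\geq V$. Algorithm~\ref{alg:exact} lists the steps.

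\begin{algorithm}[ht]
\caption{Reaching Value $V$ at Cost $O(B)$}\label{alg:exact}
\textbf{Step I: Stability Test.} Apply Theorem~\ref{thm:coarse} with target $V+\sigma/20$ and budget $KB$. If it finds a clustering, return it.

\smallskip
\textbf{Step II: Base Clustering.} Apply Theorem~\ref{thm:coarse} with target $V$ and budget $B$. Drop all clusters with fewer than $\sigma$ points, and call the result $\A$.

\smallskip
\textbf{Step III: Plans and Sites.} Compute plans for the clusters of $\A$ (Lemma~\ref{lem:plans}) and build the site problem (Definition~\ref{def:site}).

\smallskip
\textbf{Step IV: Solution.} Solve the site problem (Lemma~\ref{lem:solve}) and turn the result into a clustering (Lemma~\ref{lem:realize}).
\end{algorithm}

The algorithm uses three constants $C_1$, $C_2$, and $K$. The first two are fixed in Section~\ref{sec:structure}, and $K$ is fixed last. Until the end of Section~\ref{sec:solve}, \emph{no constant hidden in $O(\cdot)$ or $\Omega(\cdot)$ depends on $K$}. A hypothesis of the form $O(B)$ allows any fixed constant, and the conclusion holds once $K$ is large enough in terms of that constant. Only finitely many such constants occur.

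\subsection{Stable Instances}
An \emph{improvement} is a clustering of value at least $V+\sigma/20$. If Step I does not return, then every improvement costs more than $KB$. We assume this from now on, so an improvement of cost $O(B)$ is a contradiction. Raising the value of $\A$ or of $\OO$ by $\sigma/10$ gives an improvement. In particular, so does covering the points of $\A$ with one cluster fewer. We call the points not covered by $\A$ \emph{loose}.

\begin{lemma}\label{lem:sparse}
Let $z\in P$, $X\subseteq P$, and $t>0$.
\begin{enumerate}[(a)]
\item If $\sigma\,c(z,X)=O(B)$, then $X$ has fewer than $2\sigma$ loose points and fewer than $2\sigma$ points not covered by $\OO$.
\item If $t\,c(z,X)=O(B)$, then at most $3t$ points of $X$ lie in clusters $A\in\A$ with $|A|\leq t$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), we could otherwise add a cluster of $\lceil2\sigma\rceil$ such points to $\A$ or to $\OO$ at cost $O(B)$.

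In (b), each such point $x\in A$ satisfies $|A|\,c(z_A,z)=O(|A|\,c(x,z_A)+t\,c(x,z))$. The right-hand sides sum to $O(B)$. So all but at most $t$ of the points lie in clusters with $|A|\,c(z_A,z)=O(B/t)$. Two of these clusters whose sizes are within a factor $2$ could be merged at cost $O(B)$, by \eqref{eq:center} with center $z$. Their sizes thus decrease geometrically and sum to at most $2t$.
\end{proof}

\subsection{Plans for Shrinking a Cluster}
For $A,A'\in\A$, we say that $A'$ is \emph{above} $A$ if $|A'|>|A|$ and $\sigma|A|\,c(z_A,z_{A'})\leq C_1B$.

\begin{definition}[Plans]
A \emph{plan} $\pi$ for $A\in\A$ consists of a set of \emph{subplans}, which are plans for clusters above $A$, and an assignment that sends some points $x\in A$ to subplans $\pi_x$. The other points of $A$ \emph{stay}, and $s(\pi)$ is their number. The location of $\pi$ is $z_\pi=z_A$, and its cost is
\[
f(\pi)=\sum_{\text{subplans }\pi'}f(\pi')+\sum_{x\text{ sent}}\big(s(\pi_x)+|A|\big)\,c(x,z_{\pi_x}).
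\]
The \emph{trivial} plan has no subplans and cost $0$.
\end{definition}

The recursion can be deep. The following lemma avoids losing a factor per level because Lemma~\ref{lem:fl}(a) loses nothing on opening costs.

\begin{lemma}\label{lem:plans}
In polynomial time, one can compute for each $A\in\A$ a set $\Pi(A)$ of plans, including the trivial one, with the following property. For every plan $\pi^*$ for $A$ with $f(\pi^*)\leq C_2B$, some $\pi\in\Pi(A)$ has $s(\pi)\leq3s(\pi^*)$ and $f(\pi)\leq4\cdot3^pf(\pi^*)$.
\end{lemma}
\begin{proof}
Let $\mathcal{E}$ consist of $0$ and the powers of two between $1/(4\cdot3^pn)$ and $8(n\max c+C_2B)$. Process the clusters by decreasing size. For each $E\in\mathcal{E}$, apply Lemma~\ref{lem:fl}(a) with clients $A$ and penalty $E$. The facilities are the plans $\pi'\in\Pi(A')$ for $A'$ above $A$, with weight $s(\pi')+|A|$ and opening cost $3^{-p}f(\pi')$. The solution is a plan $\pi_{A,E}$. We add it to $\Pi(A)$ and store its subplans by pointers. We claim that every plan $\pi^*$ for $A$ satisfies
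\begin{equation}\label{eq:plan}
E\,s(\pi_{A,E})+3^{-p}f(\pi_{A,E})\leq E\,s(\pi^*)+2f(\pi^*).
\end{equation}
Let $\pi'$ be a subplan of $\pi^*$ for $A'$, and let $X$ be the set of points sent to it. Choose $E'\in\mathcal{E}$ between $c(z_{A'},X)$ and $2c(z_{A'},X)$. By \eqref{eq:plan} for $A'$, opening $\pi_{A',E'}$ and serving $X$ there costs at most $2f(\pi')+2(s(\pi')+|A|)\,c(z_{A'},X)$. Summing over the subplans shows that the facility location optimum is at most the right-hand side of \eqref{eq:plan}. The claim now follows from Lemma~\ref{lem:fl}(a).

Write $s^*=s(\pi^*)$ and $f^*=f(\pi^*)$, and note that plans have integer costs. If $s^*,f^*\geq1$, use \eqref{eq:plan} with $f^*/s^*\leq E\leq2f^*/s^*$. If $s^*=0$, use $E>2f^*$. If $f^*=0$, use $0<E<1/(3^pn)$.
\end{proof}

To \emph{execute} a set $\Phi$ of plans, first add all their subplans, recursively, and all trivial plans. For each $A$, pick among its plans one with the smallest $s(\pi)$, and put $\hat s_A=s(\pi)+\sigma\leq2|A|$. Then move every point that a picked plan sends to the cluster of its subplan.

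\begin{lemma}\label{lem:execute}
Suppose that the plans of $\Phi$ have total cost $O(B)$. When $\Phi$ is executed, every cluster $A$ receives at most $4\hat s_A$ points. The resulting clusters $\tilde A$ satisfy $\sum_A\hat s_A\,c(z_A,\tilde A)=O(B)$ and thus have total cost $O(B)$.
\end{lemma}
\begin{proof}
A point $x$ that moves from $A_1$ to $A$ contributes at least $\max\{\hat s_A,|A_1|\}\,c(x,z_A)$ to the cost of $\Phi$. Together with \eqref{eq:center} for the staying points, this gives the bound on the sum.

We prove the first claim by induction in order of decreasing $|A|$. By Lemma~\ref{lem:sparse}(b), at most $3\hat s_A$ points arrive from clusters of size at most $\hat s_A$. Suppose that more than $\hat s_A$ points arrive from the other clusters. Then one of them, say $x\in A_1$, has $|A_1|(c(x,z_{A_1})+c(x,z_A))=O(B/\hat s_A)$. Hence $\hat s_A|A_1|\,c(z_{A_1},z_A)=O(B)$.

Perform only the moves out of $A$ and out of the clusters larger than $A$. By induction, the result has cost $O(B)$, with a constant that does not depend on $A$. The cluster $A_1$ is unchanged, and fewer than $\hat s_A<|A_1|<|A|$ points are left in $A$. Merging them into $A_1$ gives a cluster of cost
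\[
O\big(|A_1|\cdot(c(z_{A_1},A_1)+c(z_A,A)+\hat s_A\,c(z_{A_1},z_A))\big)=O(B).
\]
This saves a cluster, which is a contradiction.
\end{proof}

\subsection{The Site Problem}
A cluster $A\in\A$ is an \emph{old site}, located at $z_A$, if some $\pi\in\Pi(A)$ has $s(\pi)\leq36\sigma$ and $f(\pi)\leq C_2B$. We then let $\pi_A$ be the cheapest such plan and $R_A$ the set of points that stay under it. The other clusters of $\A$ are \emph{permanent}, and $k_0$ is their number.

New sites are chosen greedily by radius, as in~\cite{MP03}. The \emph{core} of $z\in P$ consists of the $\lceil3\sigma/5\rceil$ loose points closest to $z$. Let $r(z)$ be their largest distance from $z$, or $\infty$ if there are too few loose points. Scan the points with $\sigma^2r(z)^p\leq10B$ by nondecreasing $r(z)$. Make $z$ a \emph{new site} if its core is disjoint from the cores of all earlier new sites.

\begin{definition}[Site Problem]\label{def:site}
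The set $Q$ of clients consists of the loose points and the sets $R_A$ of all old sites. Each $A\in\A$ owns one facility for each $\pi\in\Pi(A)$, with location $z_A$, weight $s(\pi)+\sigma$, and opening cost $f(\pi)$. Each new site owns one facility at its location, with weight $\sigma$ and opening cost $0$.

A solution declares each site open or closed, opens some facilities of permanent clusters and of open sites, and serves some clients. Its \emph{cost} is the sum of the opening costs, the connection costs, and $f(\pi_A)$ for each closed old site $A$. With $j$ open sites and $t$ served clients, its \emph{value} is $|P\setminus Q|+t-\sigma(k_0+j)$.
\end{definition}

\begin{lemma}\label{lem:separate}
No old site is above another cluster. The locations $z,z'$ of two distinct sites satisfy $\sigma^2c(z,z')=\Omega(KB)$.
\end{lemma}
\begin{proof}
Suppose that an old site $A$ is above $A_1$. Execute $\pi_A$ and merge $R_A$ into $A_1$. Since $|R_A|\leq36\sigma\leq36|A_1|$ and $|A_1|<|A|$, this saves a cluster at cost $O(B+\sigma|A_1|\,c(z_{A_1},z_A))=O(B)$.

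For two old sites, execute both plans and merge the two sets of staying points. For an old site $A$ and a new site, execute $\pi_A$ and add the core to $R_A$. For two new sites, form a new cluster from the two cores, which gains at least $\sigma/5$. Each case gives an improvement of cost $O(B+\sigma^2c(z,z'))$, and this cost must exceed $KB$.
\end{proof}

The site problem has no capacities. The next lemma shows that none are needed.

\begin{lemma}\label{lem:realize}
A solution of the site problem of cost $O(B)$ can be turned in polynomial time into a clustering of cost $O(B)$ and at least the same value.
\end{lemma}
\begin{proof}
Execute the plans of all open facilities, together with $\pi_A$ for each closed old site $A$. Remove all clients from their clusters. By Lemma~\ref{lem:separate}, the closed old sites are now empty. Create an empty cluster for each open new site, and add every served client to the cluster that owns its facility. The value is as claimed.

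Let $X$ be the set of clients added to a cluster located at $z$. All weights are at least $\sigma$, so $\sigma\,c(z,X)=O(B)$. By Lemma~\ref{lem:sparse}(a), $X$ has fewer than $2\sigma$ loose points. All but at most $\sigma$ of its other points $x\in R_A$ satisfy $c(x,z)+c(x,z_A)=O(B/\sigma^2)$. By Lemma~\ref{lem:separate}, these points come from a single old site. Hence $|X|=O(\sigma)$.

So a new cluster has size $O(\sigma)$, and the cluster $A$ has size $O(\hat s_A)$ by Lemma~\ref{lem:execute}. Every open facility of $A$ has weight at least $\hat s_A$. The cost bound follows from \eqref{eq:center} and Lemma~\ref{lem:execute}.
\end{proof}

\subsection{Existence of a Good Solution to the Site Problem}\label{sec:structure}
This section is used only in the analysis. We first pair clusters of $\A$ with clusters of $\OO$.

\paragraph{Pairing.}
Initially all points are \emph{alive}. We write $C^\circ$ for the alive part of a cluster $C$ of $\A$ or $\OO$. Repeatedly take a cluster $C$ with the largest $t=|C^\circ|$, and stop when $t\leq4\sigma$. Let $J$ be the set of shared points of $C^\circ$ whose cluster in $\A$ has size at least $t/12$. Let $u\in J$ have the least load, and let $A\in\A$ and $N\in\OO$ be its clusters. Pair $A$ with $N$, put $T_A=A^\circ\cup N^\circ$ and $t_A=t$, and declare the points of $T_A$ dead.

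For unpaired $A\in\A$, put $t_A=4\sigma$. We order $\A$ by the time of pairing, with the unpaired clusters last. Then $t_A$ is nonincreasing along this order, and $4\sigma\leq t_A\leq12|A|$. With $L=24\cdot4^p$, define
\[
A\prec A'\quad\Longleftrightarrow\quad t_{A'}>L|A|.
\]
If $A\prec A'$, then $t_{A'}\geq2\cdot4^pt_A$ and $|A'|\geq2\cdot4^p|A|$, and $A'$ is paired. In particular, $\prec$ is a strict partial order.

\begin{lemma}\label{lem:pairing}
The pairing is well defined and has the following properties.
\begin{enumerate}[(a)]
\item We have $\sum_{A\text{ paired}}t_A\,c(z_A,T_A)=O(B)$.
\item The sets $T_A$ contain fewer than $\sigma$ loose points in total.
\item If $A'$ comes before $A$ in the order and $t_At_{A'}\,c(z_A,z_{A'})=O(B)$, then $A\prec A'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sparse}(a), $C^\circ$ has fewer than $2\sigma<t/2$ private points. By Lemma~\ref{lem:sparse}(b), at most $t/4$ of its points lie in clusters of $\A$ smaller than $t/12$. So $|J|\geq t/4$. By \eqref{eq:average} and the choice of $z_A$, we have $|A|\,c(u,z_A)=O(c(u,A))$. Therefore
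\[
t\,c(z_A,T_A)=O\big(t\,c(u,T_A)+t^2c(u,z_A)\big)=O(t\,g(u))=O(g(J)).
\]
The sets $J$ are disjoint, which proves (a).

At any time, the sets $T_A$ formed so far and the alive parts of the other clusters of $\A$ form a clustering of cost $O(B)$. It has at most $|\A|$ clusters and covers all points of $\A$. Stability now gives (b). For (c), take this clustering just before $A$ is paired, or at the end if $A$ is unpaired. Then $|A^\circ|\leq t_A\leq t_{A'}$, and the cluster belonging to $A'$ has at most $2t_{A'}$ points. Merging the two saves a cluster at cost
\[
O\big(B+t_{A'}\,c(z_A,A)+t_At_{A'}\,c(z_A,z_{A'})\big).
\]
If $t_{A'}\leq L|A|$, this is $O(B)$, a contradiction.
\end{proof}

The pairing tells us how to shrink the clusters of $\A$. However, the cost of a subplan is counted again in every plan that uses it. We therefore make sure that each cluster receives points from at most one other cluster.

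\begin{lemma}\label{lem:trees}
If $C_1$ is large enough, there are a rooted forest on $\A$ and plans $\pi_A^*$ such that the subplans of $\pi_A^*$ are the plans $\pi^*_{A'}$ of the children $A'$ of $A$, and the following hold.
\begin{enumerate}[(a)]
\item We have $s(\pi_A^*)\leq3t_A$ for all $A$, and the plans of the roots have total cost $O(B)$.
\item Every unpaired cluster is a root.
\item With at most $4\sigma$ exceptions in total, each point of an unpaired cluster $A$ that lies in some $T_{A'}$ is sent away by $\pi_A^*$.
\item If $A$ is an ancestor of $A'$, then $t_A\leq t_{A'}$ and $t_A\,c(z_A,z_{A'})=O(B/\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a point $x\in A\cap T_{A'}$ with $A'\neq A$ a \emph{guest} with \emph{home} $A$ and \emph{host} $A'$. Here $A'$ comes before $A$. The \emph{charge} of $x$ is $t_{A'}\,c(x,z_{A'})$. By Lemma~\ref{lem:pairing}(a), the numbers $e(x)=|A|\,c(x,z_A)+t_{A'}\,c(x,z_{A'})$ sum to at most $B_1$, a constant multiple of $B$. Send every guest with $e(x)>B_1/t_A$ back home. This returns at most $t_A$ points to each $A$, and at most $4\sigma$ points to all unpaired clusters together.

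Define $\rho_A=2\,(B_1/(t_A|A|))^{1/p}$. We use two facts about these radii. First, $A\prec A'$ implies $\rho_{A'}\leq\rho_A/4$. Second,
\begin{equation}\label{eq:comparable}
\text{distinct $A,A'$ with $d(z_A,z_{A'})\leq2(\rho_A+\rho_{A'})$ are comparable under $\prec$.}
\end{equation}
Indeed, suppose that $A'$ comes first and $t_{A'}\leq L|A|$. Then $t_At_{A'}\rho_A^p$ and $t_At_{A'}\rho_{A'}^p$ are both $O(B)$, contrary to Lemma~\ref{lem:pairing}(c).

A remaining guest satisfies $d(z_A,z_{A'})\leq(B_1/(t_A|A|))^{1/p}+(B_1/(t_At_{A'}))^{1/p}$. The same argument shows that $A\prec A'$, and hence $d(z_A,z_{A'})\leq\rho_A$. We now change hosts while maintaining, for every guest with home $A$ and host $A'$,
\begin{equation}\label{eq:invariant}
A\prec A'\qquad\text{and}\qquad d(z_A,z_{A'})\leq\rho_A+2\rho_{A'}\leq\tfrac32\rho_A.
\end{equation}

Process the hosts $A'$ in the order of pairing. By \eqref{eq:comparable} and \eqref{eq:invariant}, the homes of the current guests of $A'$ form a chain $A_1\prec\dots\prec A_\ell$. Let $n_i$ be the number of guests from $A_i$, and let $j$ be the largest index with $n_j\geq\sum_{i<j}n_i$. The guests from $A_j$ remain at $A'$ for good, and $A_j$ becomes the parent of $A'$. The guests from $A_i$ with $i>j$ go home. The guests from $A_i$ with $i<j$ get the new host $A_j$, which is processed later. This preserves \eqref{eq:invariant}, because
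\[
d(z_{A_i},z_{A_j})\leq\rho_{A_i}+\rho_{A_j}+4\rho_{A'}\leq\rho_{A_i}+2\rho_{A_j}.
\]
In the end, $\pi_A^*$ sends each guest with home $A$ to the plan of its host. By \eqref{eq:invariant}, that host is above $A$ if $C_1\geq3^pB_1/B$. No cluster precedes an unpaired one under $\prec$, which gives (b) and (c). Summing \eqref{eq:invariant} along a path of the forest gives $d(z_A,z_{A'})\leq2\rho_A$ for an ancestor $A$ of $A'$, and hence (d). It remains to prove (a).

\emph{Sizes.} Fix $A$. Whenever points of $A$ go home from a host, they are outnumbered by the guests of that host with homes $\prec A$. These guests then remain there, go home, or move on only to hosts $\prec A$. So none of them is counted twice for $A$. By \eqref{eq:invariant}, the home $A_0$ of such a guest satisfies $d(z_{A_0},z_A)\leq2\rho_{A_0}$. By \eqref{eq:comparable}, all these homes form a chain, so their total size is at most $2t_A/L$. Apart from guests that went home, $A$ keeps at most $t_A$ points. Thus $s(\pi_A^*)\leq3t_A$.

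\emph{Costs.} When a guest moves from $A'$ to $A_j$, its charge rises by at most $2^{p-1}t_{A_j}c(z_{A'},z_{A_j})$, since $2^{p-1}t_{A_j}\leq t_{A'}$. For any guest $y$ with home $A_j$ and host $A'$, this is at most
\[
4^{p-1}t_{A_j}\big(c(y,z_{A_j})+c(y,z_{A'})\big)\leq O\big(|A_j|\,c(y,z_{A_j})\big)+\tfrac12t_{A'}\,c(y,z_{A'}).
\]
At most $n_j$ guests move, so we can use a different $y$ for each. The host of $y$ is final, and $y$ is never used again. The final total charge is therefore at most $O(B)$ plus half of itself, and so it is $O(B)$. Since $s(\pi^*_{A'})+|A|\leq4t_{A'}$ for $A\prec A'$, the plans of the roots together cost at most four times this charge.
\end{proof}

\begin{lemma}\label{lem:exist}
If $C_2$ is large enough, the site problem has a solution of cost $O(B)$ and value at least $V$.
\end{lemma}
\begin{proof}
Choose $C_2$ so that $4\cdot3^pf(\pi_A^*)\leq C_2B$ for all $A$. Let $\phi_A\in\Pi(A)$ be the plan that Lemma~\ref{lem:plans} provides for $\pi_A^*$. As a facility, $\phi_A$ has opening cost $O(f(\pi_A^*))$ and weight at most $3s(\pi_A^*)+\sigma=O(t_A)$. If $A$ is unpaired, then $s(\phi_A)\leq36\sigma$. So $A$ is an old site, and $f(\pi_A)=O(f(\pi_A^*))$. By Lemma~\ref{lem:separate}, every old site is a root. We use $\phi_A$ only if $A$ is a root or a child of a root. By Lemma~\ref{lem:trees}(a), all opening and closing costs then sum to $O(B)$.

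\paragraph{Clients in the sets $T_{A'}$.} Open every old site that is paired. If a client $x\in R_A$ is sent by $\pi_A^*$ to a child $A''$, serve it at $\phi_{A''}$. This costs at most three times its term in $f(\pi_A^*)$. If $x\in R_A$ stays and $A$ is paired, serve it at $\phi_A$, at cost $O(|A|\,c(x,z_A))$. By Lemmas~\ref{lem:pairing}(b) and~\ref{lem:trees}(c), at most $5\sigma$ clients in the sets $T_{A'}$ are left. Serve such a client $x\in T_{A'}$ at $\phi_A$, where $A$ is the paired cluster closest to the root on the path from $A'$ to its root. By Lemma~\ref{lem:trees}(b), $A$ is the root or a child of it. By Lemma~\ref{lem:trees}(d), the cost is $O(t_{A'}\,c(x,z_{A'})+B/\sigma)$. All these costs sum to $O(B)$.

\paragraph{Clients in unpaired clusters $N\in\OO$.} At the end of the pairing, $|N^\circ|\leq4\sigma$. If $|N^\circ|<\sigma$, we ignore $N$. Otherwise we open one site for $N$ and serve the clients of $N^\circ$ there.

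Suppose first that the set $J$ of shared points of $N^\circ$ has size at least $\sigma/5$. Let $u\in J$ have the least load. Its cluster $A\in\A$ is unpaired, and we use the site $A$ with the facility $\phi_A$, whose weight is $O(\sigma)$. As in Lemma~\ref{lem:pairing}, $\sigma\,c(z_A,N^\circ)=O(\sigma\,g(u))=O(g(J))$.

Otherwise $N$ has more than $4\sigma/5$ loose points. Markov's inequality gives
\[
\sigma^2r(z_N)^p\leq5\sigma\,c(z_N,N)\leq10\cost(N)\leq10B.
\]
Hence some new site $z$ has $d(z,z_N)\leq2r(z_N)$, and we use it. Then $\sigma\,c(z,N^\circ)=O(\cost(N))$. Over all $N$, the costs again sum to $O(B)$.

\paragraph{Value.} All permanent clusters are paired. So $k_0$ plus the number of open sites is at most the number of clusters of $\OO$ that were not ignored. Every client covered by $\OO$ is served, except for fewer than $\sigma$ per ignored cluster. The value is thus at least $\val(\OO)$.
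\end{proof}

\subsection{Solving the Site Problem}\label{sec:solve}

\begin{lemma}\label{lem:reserve}
For every solution of the site problem of cost $O(B)$, there is a radius $r$ with $\sigma^2r^p=O(B)$ such that each closed site has at least $\sigma/4$ unserved clients within distance $r$.
\end{lemma}
\begin{proof}
Let $\sigma^2r^p$ be a sufficiently large constant multiple of $B$. Then the core of every new site lies within distance $r$ of it. By Markov's inequality, at most $\sigma/10$ points of each $R_A$ are farther than $r$ from $z_A$, and at most $\sigma/10$ clients are served over a distance greater than $r$.

Consider a closed site, and let $X$ be its core or its set $R_A$. Let $X'$ be the set of points of $X$ that lie within distance $r$ of the site and are served within distance $r$. By Lemma~\ref{lem:separate}, they are served at permanent clusters.

Let $S_0$ be the solution that opens exactly the old sites and serves each $R_A$ at the trivial plan of $A$. It has value $\val(\A)$ and cost $O(B)$. By Lemma~\ref{lem:realize}, no solution of cost $O(B)$ exceeds this value by $\sigma/10$ or more.

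If the site is new, add to $S_0$ the clients $X'$ with their facilities. This shows $|X'|<\sigma/10$. If the site is old, close it in $S_0$, and of its clients serve only $X'$, with their facilities. This shows $\sigma-|X\setminus X'|<\sigma/10$. In both cases $|X\setminus X'|\geq\sigma/2$. All but $\sigma/5$ of these points are unserved and within distance $r$ of the site.
\end{proof}

\begin{lemma}\label{lem:solve}
In polynomial time, one can find a solution of the site problem of cost $O(B)$ and value at least $V$.
\end{lemma}
\begin{proof}
Consider the solution of Lemma~\ref{lem:exist}, and suppose first that it has both open and closed sites. By trying all pairs, we may assume that we know an open site $z_1$ and a closed site $z_0$ at the smallest distance $D$. By Lemma~\ref{lem:separate}, $\sigma^2D^p=\Omega(KB)$. So for large $K$, the radius $r$ of Lemma~\ref{lem:reserve} is at most $D/8$.

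A client served over a distance greater than $D/8$ pays at least $\sigma(D/8)^p$. The number of such clients is $O(\sigma/K)$, which is at most $\sigma/4$. Stop serving them, and serve equally many of the previously unserved clients within distance $r$ of $z_0$. To do so, open a facility $\phi$ of $z_1$ with weight at most $37\sigma$ and opening cost at most $C_2B$. For an old site $A$ this is $\pi_A$, and for a new site it is its only facility. Each new client pays $O(\sigma D^p)$. The value is unchanged and the cost is still $O(B)$.

Join two sites if their distance is less than $D$. In each connected component, all sites have the same state. The \emph{region} of a component is the set of clients within distance $D/8$ of one of its sites. These regions are disjoint, and the remaining clients form one more region.

Apart from the new connections to $\phi$, all connections have length at most $D/8$. Through such connections, a facility of a site serves only the region of its own component. A facility of a permanent cluster serves the region of at most one component, since otherwise two components would be within distance $D/2$. So if every region pays separately for the facilities that it uses, the total cost remains $O(B)$.

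For each region, each state of its component, and each number $t$, apply Lemma~\ref{lem:fl}(b) to serve $t$ clients of the region. The available facilities are those of the permanent clusters and, if the component is open, those of its sites. In the region of $z_0$ we also allow $\phi$, and we require the component of $z_1$ to be open. For a closed component, add the costs $f(\pi_A)$ of its old sites. Now choose one of the computed solutions per region so that the value is at least $V$ and the total cost is least. This is a dynamic program over the number of open sites and the number of served clients. By the preceding paragraph, the result has cost $O(B)$.

If all sites have the same state, it suffices to apply Lemma~\ref{lem:fl}(b) to all clients, for both states and all $t$. We return the cheapest solution of value at least $V$ found in any of the cases.
\end{proof}

\begin{theorem}\label{thm:exact}
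Let $\sigma\geq1$ and $B\geq1$. If some clustering has value at least $V$ and cost at most $B$, then Algorithm~\ref{alg:exact} finds a clustering of value at least $V$ and cost $O(B)$ in polynomial time.
\end{theorem}
\begin{proof}
Fix $K$ large enough for all of the above lemmas. A clustering returned in Step I has value at least $V$ and cost $O(KB)$. Otherwise Lemmas~\ref{lem:solve} and~\ref{lem:realize} apply.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sec:main}
If $\OPT=0$, the $k$ largest classes of coincident points form an optimal solution. Otherwise we try all powers of two up to $2\cost(P)$ as $B$ and keep the cheapest feasible result. It suffices to analyze a run with $\OPT\leq B\leq2\OPT$.

For any price $\sigma\in[1,n]$, Theorem~\ref{thm:exact} gives a clustering $\C^\sigma$ of cost $O(B)$ with
\[
\cov(\C^\sigma)\geq n-m+\sigma\big(|\C^\sigma|-k\big).
\]
For $\sigma=n$, the empty clustering has this property, and we use it. If $|\C^1|\leq k$, add uncovered points to $\C^1$ as singleton clusters until there are $k$ clusters or no uncovered points. This costs nothing and gives a feasible solution.

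Otherwise, binary search over the multiples of $\eta=1/(2n)$ finds $\A=\C^\sigma$ and $\B=\C^{\sigma+\eta}$ with $|\A|>k\geq|\B|$. Choose $a,b\geq0$ with $a+b=1$ and $a|\A|+b|\B|=k$. Then
\[
a\cov(\A)+b\cov(\B)\geq n-m-\eta k>n-m-1.
\]
By Theorem~\ref{thm:concave}, we obtain at most $k$ clusters of total cost $O(B)=O(\OPT)$ that cover more than $n-m-1$ points, and hence at least $n-m$. All steps are deterministic and use rational numbers of polynomial length.\hspace*{\fill}\qed

\end{document}
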